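\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[height=22.5cm,width=16cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Rtheorem}{Retract Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tw}[1]{{#1}^{\natural}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\diag}{diag}

\title[A retract which is not stably polynomial]{A retract of a complex polynomial ring which is not stably polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a retract of a polynomial ring over the complex numbers which does not become a polynomial ring after adjoining any number of variables. Thus Costa's question on retracts has a negative answer even in its stable form. The obstruction is a torsion invariant built from mixed Hodge theory and Poincar\'e duality. In our example it is a power of the golden ratio.
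\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field. A $K$-subalgebra $A$ of $K[x_1,\dots,x_n]$ is a \emph{retract} if the identity of $A$ extends to a homomorphism $K[x_1,\dots,x_n]\to A$. Geometrically, $\operatorname{Spec}A$ is the image of an idempotent polynomial self-map of $\A^n$, and we call it a retract of affine space. The retracts are the finitely generated projective objects among commutative $K$-algebras. Costa (\cite{Co77}) asked whether they are free, that is, whether they are polynomial rings. He settled the case of two variables, and Nagamine (\cite{Na19}) added a third.

\medskip

(Costa) \textit{Every retract of $K[x_1,x_2]$ is a polynomial ring.}

\medskip

(Nagamine) \textit{In characteristic zero, every retract of $K[x_1,x_2,x_3]$ is a polynomial ring.}

\medskip

Further positive results can be found in \cite{CDDG}. Two varieties $X$ and $X'$ are \emph{stably isomorphic} if $X\times\A^k\cong X'\times\A^l$ for some $k$ and $l$, and $A$ is \emph{stably polynomial} if $\operatorname{Spec}A$ is stably isomorphic to a point. A stably polynomial algebra is a retract. Hence every counterexample to Zariski's cancellation problem, over whichever field, gives a negative answer to Costa's question over that field. The first ones are due to Gupta (\cite{Gu14}), who built on work of Asanuma (\cite{As87}).

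\medskip

(Gupta) \textit{In positive characteristic there is a stably polynomial algebra of dimension three which is not a polynomial ring.}

\medskip

No example of this kind bears on the stable form of the question: \emph{is every retract stably polynomial?} The usual invariants do not help. A complex retract is smooth and $\A^1$-contractible, and all its vector bundles are trivial. Moreover, many pathologies are known to disappear after stabilization.

\medskip

(Asanuma) \textit{Let $X\to\A^n$ be a flat morphism of affine varieties whose scheme-theoretic fibers are affine spaces. Then $X$ is stably isomorphic to a point.}

\medskip

We show that the stable question has a negative answer over $\C$.

The obstruction is defined as follows. Let $S$ be the Hodge structure on the first cohomology of the genus two curve $b^2=1-a^5$. Its endomorphism field contains $\sqrt5$. In the compactly supported cohomology of a variety $Z$, we take the part made up of Tate twists of $S$, and in this part we take one real eigenspace of $\sqrt5$. We prove that the determinant of this graded vector space carries a canonical norm. If $Z$ is smooth and contractible, the vector space is zero and its determinant is $\mathbb R$. The norm of $1$ is then a positive number $\tau(Z)$, the \emph{torsion} of $Z$. It depends only on the stable isomorphism class of $Z$, and it is $1$ for a point.

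Put $\varphi=(1+\sqrt5)/2$. We prove the following.

\begin{Rtheorem}
There is a smooth rational complex affine variety $X$ which is a retract of affine space and satisfies $\tau(X^m)=\varphi^{-4m}$ for all $m\geq0$. In particular, $X\times\A^k$ is not an affine space for any $k$, and the powers of $X$ are pairwise not stably isomorphic.
\end{Rtheorem}

We know of no earlier example, over any field, of a retract which is not stably polynomial. The theorem also shows that a smooth affine $\A^1$-contractible variety need not be stably an affine space, and need not be the quotient of an affine space by a free unipotent action. Strictly quasi-affine examples of the latter phenomenon were given by Asok, Doran and Fasel (\cite{ADF}). We do not estimate the dimension of $X$, and we do not decide whether $X$ is a direct factor of an affine space.

The construction imitates simple homotopy theory (\cite{Mi66}). We realize the classical unit $u=g+g^{-1}-1$ of the integral group ring of a group of order five by a morphism $j\colon Y\to Y'$ of smooth affine varieties. Then we embed $Y'$ into an affine space and replace it by $Y$. The resulting variety $X$ inherits the torsion of $u$. It is a retract because $\diag(u,u^{-1})$ is a product of elementary matrices.

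The replacement is a higher codimensional version of an affine modification (\cite{KZ99}). Related constructions occur in \cite{ADO}, and Asanuma combined Rees algebras with the stable equivalence of embeddings in \cite{As99}. Our construction of the norm follows Bittner's use of weak factorization (\cite{Bi04}). Norms on determinant lines defined by Poincar\'e duality appear in topology in \cite{FT00}, and cohomological invariants of the higher $K$-theory of varieties are studied in \cite{CWZ} and \cite{BGN}.

\section{Trivial fibrations}

\subsection{Stably trivial varieties}

Varieties are reduced and quasi-projective, and they are defined over $\C$ unless we say otherwise. An \emph{affine bundle} is a torsor under a vector bundle. It is Zariski locally trivial, and over an affine base it is a vector bundle. Every quasi-affine variety $Y$ carries a \emph{Jouanolou bundle}, that is, an affine bundle with affine total space. Indeed, if $Y$ is the complement of $\{r_1=\dots=r_n=0\}$ in an affine variety, we can take $\{\sum t_ir_i=1\}$. This can be done equivariantly for a finite group.

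Let $K\supset\C$ be a field. A smooth quasi-affine $K$-variety is \emph{stably trivial} if it carries an affine bundle whose total space is an affine space over $K$. A \emph{trivial fibration} is a smooth morphism of smooth quasi-affine varieties all of whose scheme-theoretic fibers are stably trivial over their residue fields.

Besides the Quillen--Suslin theorem, we use two results on a smooth affine $K$-variety $Y$.
\begin{itemize}
\item Every vector bundle on $Y\times\A^k$ is pulled back from $Y$ (\cite{Li81}).
\item If $P\to Y$ is a flat morphism of affine varieties whose scheme-theoretic fibers are affine $n$-spaces, then for some $k$ the variety $P\times\A^k$ is isomorphic over $Y$ to a vector bundle on $Y\times\A^k$ (Theorem~3.4 in \cite{As87}).
\end{itemize}

\begin{lemma}\label{lem:trivial}
\begin{enumerate}
\item An affine variety is stably trivial if and only if it is stably an affine space. The total space of an affine bundle is stably trivial if and only if the base is.
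\item If $P\to Y$ is a trivial fibration of affine varieties, then $P\times\A^k$ is isomorphic over $Y$ to a vector bundle on $Y$ for some $k$.
\item Trivial fibrations are stable under base change and composition. Over an affine base they have sections.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J_1\to J$ be a vector bundle on an affine variety. If $J_1$ or $J$ is stably an affine space, then $J$ is a retract of affine space. So the bundle is trivial, and both are stably affine spaces. The fiber product of two Jouanolou bundles of $Y$ is a vector bundle over each. Therefore $Y$ is stably trivial if and only if one, and then every, Jouanolou bundle $J$ is stably an affine space. If $Y_1\to Y$ is an affine bundle, then $J\times_YY_1$ is a Jouanolou bundle of $Y_1$ and a vector bundle on $J$. This proves (1).

In (2), spreading out and noetherian induction give a single $k$ for which all fibers of $P\times\A^k\to Y$ are affine spaces. Now apply the two results quoted above.

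Stability under base change is clear. Sections are obtained by applying (2) to a Jouanolou bundle of $P$. For composition, we must show that the total space $P$ of a trivial fibration over a stably trivial $K$-variety $Y$ is stably trivial. By (1) we may assume that $Y$ is an affine space and that $P$ is affine. Then (2) applies.
\end{proof}

\begin{example}\label{ex:quadric}
For $\xi=(v,y,z)\in\A^n\times\A^n\times\A^1$ put $q(\xi)=z(1-z)-v\cdot y$, and let
\[Q_n=\{q=0\},\qquad E^Q_n=\{v=0,\ z=1\}\subset Q_n.\]
The projection $v\colon Q_n\to\A^n$ is smooth, and the fibers of its restriction to $Q_n\setminus E_n^Q$ are affine spaces. So $Q_n\setminus E_n^Q$ is stably trivial, and the class $[E_n^Q]$ generates $H^{2n}(Q_n,\Z)\cong\Z$.
\end{example}

\subsection{Simple maps}

A morphism $j\colon Y\to Y'$ of smooth affine varieties is \emph{simple} if there are trivial fibrations $p\colon P\to Y$ and $p'\colon P\to Y'$ and a section $s$ of $p$ such that $j=p's$. Trivial fibrations of affine varieties and their sections are simple.

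\begin{lemma}\label{lem:simple}
A composition of simple maps is simple. Let $p\colon P\to Y$ be a trivial fibration of affine varieties. Then $j\colon Y\to Y'$ is simple if and only if $jp$ is, and $h\colon Y''\to P$ is simple if and only if $ph$ is.
\end{lemma}

\begin{proof}
If $j_1=p_1's_1$ and $j_2=p_2's_2$ are composable, use the fiber product of $P_1$ and $P_2$ over the middle variety, with the section $(s_1,s_2j_1)$. If $jp$ is simple and $s$ is a section of $p$, then $j=jps$ is simple. If $ph=p_1's_1$ is simple, use $P_1\times_YP$ with the section $(s_1,h)$.
\end{proof}

\subsection{The extension property}

We consider triples $(W,Y',j)$, where $W$ is an affine space, $Y'\subset W$ is a closed subvariety and $j\colon Y\to Y'$ is a morphism. We always assume that $Y$ and $Y'$ are smooth, connected and affine, and that their tangent bundles are stably trivial.

An \emph{admissible pair} on an affine $\C$-scheme $Z$ consists of morphisms $w\colon Z\to W$ and $l\colon w^{-1}(Y')\to Y$ such that $jl=w$ on $w^{-1}(Y')$. Here and below preimages are scheme-theoretic. The triple has the \emph{extension property} if every admissible pair on a closed subscheme of an affine scheme $Z$ extends to an admissible pair on $Z$. For example, $(W,Y',\id)$ has this property.

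Let $\kappa\colon Y\to H$ be a morphism to an affine space. We call $(W\times H,Y'\times H,(j,\kappa))$ a \emph{thickening} of the triple. An admissible pair for it amounts to an admissible pair $(w,l)$ for the triple, together with an extension of $\kappa l$ to a morphism $Z\to H$. Functions on two closed subschemes of $Z$ which agree on the intersection have a common extension. Therefore a thickening has the extension property if and only if the triple has.

\begin{proposition}\label{prop:extension}
If $j$ is simple, then $(W\times W',Y'\times 0,j)$ has the extension property for some affine space $W'$.
\end{proposition}

\begin{proof}
Write $j=p's$ as above. We may replace $P$ by an affine bundle over it, since $s$ lifts. By Lemma~\ref{lem:trivial}, and after adding a complementary vector bundle, we may assume $P=Y\times\A^k$. After a translation, $s$ is the zero section. Enlarging $k$, we can make $p'$ a vector bundle $\mathcal E$ on $Y'$. The restriction of $TP$ to its zero section is $\mathcal E\oplus TY'$, so $\mathcal E$ is stably trivial. Enlarging $k$ again, we obtain an isomorphism $P\cong Y'\times\A^{k'}$ whose first component is $p'$.

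Embed $Y$ into an affine space $H$. We now have closed embeddings $i$ of $P$ into $W\times\A^{k'}$ and $i'$ of $P$ into $W':=H\times\A^k$. In the product of these two spaces, both $(i,0)$ and $(0,i')$ are carried to $(i,i')$ by shears. So they define isomorphic triples, with $s$ as the third entry. The first is a thickening of $(W\times W',Y'\times0,j)$. The second is a thickening of $(W\times\A^{k'}\times H,0\times Y,\id)$, which has the extension property.
\end{proof}

\begin{proposition}\label{prop:retract}
Let $(W,Y',j)$ have the extension property. Assume that $Y'$ is the zero fiber of a morphism $F\colon W\to\C^c$, $c\geq1$, which is smooth along $Y'$. Then there are a smooth rational retract $X$ of affine space and a morphism $h\colon X\to W$ transversal to $Y'$ such that
\begin{enumerate}
\item $h$ is a trivial fibration over $W\setminus Y'$, and
\item $h^{-1}(Y')\to Y'$ is a trivial fibration $h^{-1}(Y')\to Y$ followed by $j$.
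\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to treat a thickening. So we may assume that $j$ is a closed embedding with trivial normal bundle, say of rank $e$. Choose $\sigma\colon W\to\C^e$ vanishing on $Y$ and inducing a basis of the conormal bundle of $Y$ in $Y'$. Then $Y'\cap\{\sigma=0\}$ is the disjoint union of $Y$ and a closed subscheme $Y^*$. Put
\[X'=\{(w,\chi)\in(W\setminus Y^*)\times\Hom(\C^c,\C^e);\ \sigma(w)=\chi F(w)\}.\]
Over $W\setminus Y'$ this is an affine bundle, and the preimage of $Y'$ is $Y\times\Hom(\C^c,\C^e)$. Along this preimage the components of $\sigma-\chi F$ and $F$ have independent differentials. Hence $X'$ is smooth, irreducible and rational, and $X'\to W$ is transversal to $Y'$. Let $X\to X'$ be a Jouanolou bundle. Then (1) and (2) hold.

Embed $X$ into an affine space $Z$. By the extension property, $h$ extends to a morphism $w\colon Z\to W$ with $w^{-1}(Y')=w^{-1}(Y)$. So $w$ avoids $Y^*$, and $\sigma(w)=\chi_1F(w)$ for a matrix $\chi_1$ of functions on $Z$. On $X$, the rows of $\chi_1-\chi$ are relations between the components of $Fh$. By transversality they are combinations of Koszul relations, and these lift to $Z$. We may thus assume $\chi_1=\chi$ on $X$, so that $(w,\chi_1)\colon Z\to X'$ extends $X\to X'$. The pullback of the Jouanolou bundle to $Z$ is a vector bundle, so its tautological section over $X$ extends to $Z$. This gives a retraction $Z\to X$.
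\end{proof}

\section{Torsion}

\subsection{The Volume Theorem}

Let $\Gamma\subset\C^*$ be the group of fifth roots of unity and let $g$ be a generator. It acts freely on
\[C=\{(a,b);\ b^2=1-a^5,\ a\neq0\}\]
by multiplication on $a$, with quotient $D=\A^1\setminus\{\pm1\}$. Let $S$ be the rational Hodge structure on the first cohomology of the smooth completion of $C$. It has dimension four and complex multiplication by the fifth cyclotomic field. This field has no proper CM subfield. So $S$ is simple, and its endomorphism algebra is this field, generated by $g$.

For a polarizable rational Hodge structure $H$, let $H_S$ be the sum of all substructures isomorphic to Tate twists of $S$. The element $g+g^{-1}$ acts on $H_S$ and commutes with all morphisms. Let $\Phi H\subset H_S\otimes\mathbb R$ be its eigenspace for the eigenvalue $2\cos(2\pi/5)=\varphi^{-1}$. For a graded-polarizable mixed Hodge structure we put $\Phi H=\Phi(\operatorname{gr}^WH)$. The functor $\Phi$ is exact and insensitive to Tate twists, and $\dim\Phi S=2$.

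From now on cohomology has rational coefficients unless indicated, and it carries the mixed Hodge structure of \cite{De74}. For a variety $Z$, possibly singular or reducible, we consider the real line
\[L(Z)=\bigotimes_i\bigl(\det\Phi H^i_c(Z)\bigr)^{\otimes(-1)^i}.\]
A \emph{volume} on $Z$ is a norm on $L(Z)$. Since we only deal with norms, signs will play no role.

If $Z'\subset Z$ is closed, the long exact sequence identifies $L(Z)$ with $L(Z')\otimes L(Z\setminus Z')$. Given a finite filtration of $Z$ by closed subsets, every way of iterating this rule yields the identification defined by the spectral sequence of the filtration, which is a spectral sequence of mixed Hodge structures. The identification depends only on the strata. Indeed, two orderings which come from closed filtrations differ by interchanges of neighboring strata that are open and closed in their union.

Let $P$ be smooth, projective and equidimensional. The dual of $S$ is a Tate twist of $S$, and $g+g^{-1}$ is self-adjoint for every Hodge pairing between Tate twists of $S$. Hence the Poincar\'e pairing is non-degenerate on $\Phi H^*(P)$, which lies in odd degrees. The formula
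\[\|e_1\wedge\dots\wedge e_r\|=|\det(\langle e_i,e_j\rangle)|^{1/2}\]
defines a norm on $\det\Phi H^*(P)$ and thus a volume on $P$. We call it the \emph{duality volume}.

\begin{theorem}[Volume Theorem]\label{thm:volume}
There is a unique way to assign a volume $\mu_Z$ to every variety $Z$ such that
\begin{enumerate}
\item isomorphisms preserve volumes,
\item $\mu_Z=\mu_{Z'}\otimes\mu_{Z\setminus Z'}$ for every closed subset $Z'\subset Z$, and
\item $\mu_P$ is the duality volume if $P$ is smooth, projective and equidimensional.
\end{enumerate}
\end{theorem}

\subsection{The proof of Theorem~\ref{thm:volume}}

We argue by induction on the dimension, starting with the empty variety. Let $\dim Z\leq d$. Choose a smooth open subset $U\subset Z$ of pure dimension $d$, possibly empty, with $\dim(Z\setminus U)<d$. Choose a smooth projective variety $P$ containing $U$ as a dense open subset. The formulas
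\[\mu_P=\mu_{P\setminus U}\otimes\mu_U,\qquad \mu_Z=\mu_{Z\setminus U}\otimes\mu_U\]
determine $\mu_Z$. This proves uniqueness, and we take them as the definition.

It suffices to show that $\mu_Z$ does not depend on the choices. Then (1) and (3) are immediate, and (2) follows by choosing $U$ so that each of its components lies in $Z'$ or in $Z\setminus Z'$.

By (2) in lower dimensions, shrinking $U$ has no effect. By weak factorization (Theorem~0.1.1 in \cite{AKMW}), two smooth projective completions of $U$ are joined by a chain of smooth projective completions, in which each step is a blow-up or blow-down with a smooth connected center disjoint from $U$. So let $\widehat P\to P$ be the blow-up of a center $M$ of codimension $c\geq2$, with exceptional divisor $\iota\colon N\to\widehat P$. We have to show that the pairs $(P,M)$ and $(\widehat P,N)$ give the same volume on $P\setminus M=\widehat P\setminus N$.

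The long exact sequence of $(P,M)$ is a subcomplex of that of $(\widehat P,N)$. The quotient complex is the isomorphism
\begin{equation}\label{eq:quotient}
\iota^*\colon H^*(\widehat P)/H^*(P)\longrightarrow H^*(N)/H^*(M).
\end{equation}
Torsion is multiplicative in short exact sequences of acyclic complexes (\cite{Mi66}, \S3). It is therefore enough to prove that $\Phi$ applied to \eqref{eq:quotient} preserves the quotient norms on the determinants.

Put $\omega=\iota^*[N]$. We have decompositions of Hodge structures
\[H^*(N)=\bigoplus_{i=0}^{c-1}\omega^iH^*(M),\qquad
H^*(\widehat P)=H^*(P)\oplus\bigoplus_{i=0}^{c-2}\iota_*\bigl(\omega^iH^*(M)\bigr).\]
On $N$, the pairing $\langle\omega^i\alpha,\omega^{i'}\alpha'\rangle$ vanishes for $i+i'<c-1$ and equals $\pm\langle\alpha,\alpha'\rangle$ for $i+i'=c-1$. So the Gram matrix is block anti-triangular, and the duality volume of $N$ is the product of $c$ copies of that of $M$.

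On $\widehat P$, the summand $H^*(P)$ is embedded isometrically and is orthogonal to the others. Moreover,
\[\langle\iota_*(\omega^i\alpha),\iota_*(\omega^{i'}\alpha')\rangle=\int_N\omega^{i+i'+1}\alpha\alpha'.\]
So the duality volume of $\widehat P$ is the product of that of $P$ and $c-1$ copies of that of $M$. Since $\iota^*\iota_*(\omega^i\alpha)=\omega^{i+1}\alpha$, the map \eqref{eq:quotient} matches these $c-1$ copies with the last $c-1$ copies in $H^*(N)$. This completes the proof.

\subsection{The torsion of a morphism}

Let $h\colon Z_1\to Z_2$ be a morphism of smooth connected varieties. The Poincar\'e dual of $h^*$ is a map $h_!\colon H^*_c(Z_1)\to H_c^*(Z_2)$ of even degree. Up to a Tate twist it is a morphism of mixed Hodge structures. If $\Phi h_!$ is an isomorphism, it carries $\mu_{Z_1}$ to $\tau(h)\mu_{Z_2}$ for a number $\tau(h)>0$, the \emph{torsion} of $h$. Torsion is multiplicative under composition. If $\Phi H_c^*(Z)=0$, we write $\tau(Z)$ for the torsion of the map from $Z$ to a point.

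\begin{lemma}\label{lem:torsion}
\begin{enumerate}
\item A trivial fibration has torsion $1$. In particular, $\tau(Z)$ depends only on the stable isomorphism class of $Z$.
\item Let $h$ be transversal to a smooth connected closed subvariety $Z_2'\subsetneq Z_2$ with connected non-empty preimage. Let $h'$ and $h^\circ$ be the restrictions of $h$ over $Z_2'$ and over its complement. If $\tau(h')$ and $\tau(h^\circ)$ are defined, then $\tau(h)=\tau(h')\tau(h^\circ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an affine bundle over an arbitrary variety, integration along the fibers is an isomorphism on $H_c^*$ which commutes with the long exact sequences. Use it to transport $\mu_{Z\times\A^1}$ to a volume on $Z$. These volumes satisfy (1) and (2) of Theorem~\ref{thm:volume}. They satisfy (3) by the computation of the duality volume of a projective bundle, applied to $P\times\PP^1$. By uniqueness they coincide with $\mu_Z$. Stratifying the base, we see that every affine bundle preserves volumes.

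Now let $P\to Y$ be a trivial fibration. Choose Jouanolou bundles $J\to Y$ and $J'\to P\times_YJ$. By Lemma~\ref{lem:trivial}, $J'\times\A^k\to J$ is a vector bundle for some $k$. So the maps from $J'\times\A^k$ to $P$ and to $Y$ are both compositions of affine bundles. This proves (1).

Gysin sequences are natural for transversal maps. Dually, $h^\circ_!$, $h_!$ and $h'_!$ form a morphism of long exact sequences. It becomes an isomorphism after applying $\Phi$, and (2) follows from Theorem~\ref{thm:volume}~(2).
\end{proof}

\section{Bouquets}

\subsection{Twisting by the curve}

For a $\Gamma$-variety $Y$ put $\tw Y=(C\times Y)/\Gamma$. This is a functor to varieties over $D$ which preserves fiber products. It takes $\Gamma$-modules to vector bundles on $D$, and these are trivial. We call a $\Gamma$-morphism $p$ \emph{$\Gamma$-trivial} if $\tw p$ is a trivial fibration, and \emph{$\Gamma$-simple} if $\tw p$ is simple.

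The $\Gamma$-trivial maps are trivial fibrations, and they are stable under composition and base change. By descent they include the equivariant affine bundles. We will use the following criterion throughout. Let $p\colon P\to Y$ be a smooth $\Gamma$-morphism, and let $L_a\subset Y$ be finitely many disjoint smooth closed subvarieties which are freely permuted by $\Gamma$. If $p$ is $\Gamma$-trivial over $Y\setminus\bigcup L_a$ and a trivial fibration over each $L_a$, then $p$ is $\Gamma$-trivial. This holds because $\tw{(\Gamma\times L_a)}=C\times L_a$.

Let $\Lambda$ be a $\Gamma$-module with a submodule $\Lambda_0$. For a variety $T$ over $\Lambda$, let $T_0$ be the preimage of $\Lambda_0$. A \emph{bouquet over $\Lambda$} of codimension $n\geq1$ is a smooth affine $\Gamma$-variety $T$ with a smooth $\Gamma$-morphism $T\to\Lambda$ and disjoint smooth closed subvarieties $E_a\subset T_0$ of codimension $n$ in $T_0$, its \emph{cells}, such that
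\begin{itemize}
\item the cells are indexed equivariantly by a finite free $\Gamma$-set,
\item each $E_a\to\Lambda_0$ is a trivial fibration, and
\item the map from $T^\circ:=T\setminus\bigcup E_a$ to $\Lambda$ is $\Gamma$-trivial.
\end{itemize}
The classes $[E_a]$ then form a basis of the reduced integral cohomology of $T_0$. For $\Lambda=0$ we speak of an \emph{absolute bouquet}. A bouquet over $\Lambda$ is also an absolute bouquet, of codimension $n+\dim\Lambda/\Lambda_0$.

\begin{lemma}\label{lem:roof}
Let $T'$ and $T''$ be bouquets over $\Lambda$ with the same index set and the same codimension.
\begin{enumerate}
\item There is a bouquet $T$ with $\Gamma$-trivial maps to $T'$ and $T''$ over $\Lambda$ such that $E_a$ is the preimage of both $E_a'$ and $E_a''$.
\item A $\Gamma$-morphism $j\colon T'\to T''$ over $\Lambda$ with $j^{-1}(E_a'')=E_a'$ for all $a$ is $\Gamma$-simple.
\end{enumerate}
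\end{lemma}

\begin{proof}
The cells are retracts of affine space, so their conormal bundles in $T_0'$ are trivial. Choose a basis for one cell in each orbit, transport it by $\Gamma$, lift it and average. This gives an invariant map $v'\colon T'\to\C^n$ which vanishes on $E'=\bigcup E_a'$ and induces a basis of its conormal bundle in $T_0'$. Each $E'_a$ is open and closed in $T_0'\cap\{v'=0\}$. Choose also a $\Gamma$-morphism $r'$ from $T'$ to a $\Gamma$-module $G'$ with zero scheme $E'$. Define $v''$, $r''$ and $G''$ in the same way.

In $(T'\times_\Lambda T'')\times\Hom(G'\otimes G'',\C^n)$ consider the equation
\[v'(t')-v''(t'')=\chi\bigl(r'(t')\otimes r''(t'')\bigr).\]
If $t'\in E'$, it forces $t''\in T_0''\cap\{v''=0\}$, and symmetrically. So the solutions for which, for some $a$, exactly one of the conditions $t'\in E_a'$ and $t''\in E_a''$ holds form a closed subset. Let $P$ be its complement in the scheme of solutions.

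At points of $P$ outside the cells, the equation is submersive in $\chi$. At the other points it is submersive along the fibers of $T''\to\Lambda$, because $E''\to\Lambda_0$ is smooth. Hence $P\to T'$ is smooth. Over $T'^\circ$, the variety $P$ is an equivariant affine bundle on $T'^\circ\times_\Lambda T''^\circ$. Over $E_a'$, it is the product of $E_a'\times_{\Lambda_0}E_a''$ and an affine space. So $P\to T'$ is $\Gamma$-trivial, and by symmetry so is $P\to T''$.

For (1), take an equivariant Jouanolou bundle of $P$. For (2), choose $v'=v''j$. Then $(\id,j,0)$ is a section of $P\to T'$.
\end{proof}

\subsection{Two models}

From now on put
\[B_1=\Gamma,\qquad B_2=2\Gamma,\qquad B=B_1\cup B_2\subset\C^*.\]
Let $\Lambda=\C\times\C^B$ have coordinates $\eta$ and $x=(x_\alpha)_{\alpha\in B}$, and let $\Lambda_0=\{x=0\}$. The group $\Gamma$ acts on $\eta$ by multiplication, and it permutes all variables indexed by $B$. We abbreviate $c_\beta=\eta/\beta-1$ and $e=(1,0)\in\C^2$.

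Let $A$ be one of $B_1$, $B_2$ and $B$. For each $\beta\in A$ we adjoin to $\Lambda$ variables $\xi_\beta=(v_\beta,y_\beta,z_\beta)\in\A^2\times\A^2\times\A^1$, $\lambda_\beta$, and $t_{\beta\alpha}$ with $\alpha\in B$. Call the resulting $\Gamma$-module $V(A)$. Let $R(A)\subset V(A)$ be defined by the equations
\[F_\beta:=q(\xi_\beta)-\lambda_\beta(c_\beta+t_{\beta\beta}x_\beta)-\sum_{\alpha\neq\beta}t_{\beta\alpha}x_\alpha=0,\qquad\beta\in A.\]
Let $\ell_\beta$ be the vector with the ten components $c_\beta+t_{\beta\beta}x_\beta$ and $x_\alpha$, $\alpha\neq\beta$. Finally let $\Gamma$ act on $v\in\C^2$ by multiplication, and define
\[T(A)=\{\lambda_\beta=x_\beta,\ v_\beta=v/\beta-e\ \text{ for all }\beta\in A\}\subset\C^2\times R(A).\]

\begin{lemma}\label{lem:models}
\begin{enumerate}
\item $R(A)$ is an absolute bouquet of codimension $12$ with cells $E^R_\beta=\{\ell_\beta=0,\ v_\beta=0,\ z_\beta=1\}$.
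\item $T(A)$ is a bouquet over $\Lambda$ of codimension $2$ with cells $E_\beta=\{x=0,\ v=\beta e,\ z_\beta=1\}$.
\item The projection $T(B)\to R(B)$ is $\Gamma$-simple.
\end{enumerate}
The equations of $R(A)$ and of $T(A)$ have independent differentials.
\end{lemma}

\begin{proof}
(1) Project to the space with coordinates $\eta$, $x$ and $t_{\beta\beta}$, $\beta\in A$. In it, the sets $L_\beta=\{\ell_\beta=0\}$ are affine spaces of codimension ten. They are disjoint, since $\ell_\beta=\ell_\alpha=0$ with $\alpha\neq\beta$ implies $x=0$ and then $\beta=\eta=\alpha$. Outside $L_\beta$, the equation $F_\beta=0$ is affine linear in $\lambda_\beta$ and the $t_{\beta\alpha}$, $\alpha\ne\beta$, with non-zero linear part. On $L_\beta$ it says $\xi_\beta\in Q_2$. So the projection is smooth, and the claim follows from Example~\ref{ex:quadric}.

(2) Project to $\C^2\times\Lambda$. Up to sign, the coefficients of $y_\beta$, $t_{\beta\beta}$ and $t_{\beta\alpha}$ in $F_\beta$ are $v/\beta-e$, $x_\beta^2$ and $x_\alpha$. They vanish simultaneously only on $\{v=\beta e,\ x=0\}$, and there the equation says $z_\beta\in\{0,1\}$. So the projection is smooth, and it becomes $\Gamma$-trivial once the $E_\beta$ are removed. In (1) and (2) we have also seen that the equations have independent differentials.

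(3) Let $Z_\beta\subset T(B)$ be the preimage of $E_\beta^R$. Consider the smooth map $v\colon T(B)\to\C^2$. For $v\neq\beta e$, the equation $F_\beta=0$ is affine linear in $y_\beta$ with non-zero linear part. For $v=\beta e$ it reads
\[z_\beta(1-z_\beta)=(c_\beta+t_{\beta\beta}x_\beta)\,x_\beta+\sum_{\alpha\neq\beta}x_\alpha t_{\beta\alpha}.\]
We may use $c_\beta+t_{\beta\beta}x_\beta$ as a coordinate in place of $\eta$. Then the fiber over $\beta e$ is the product of $Q_{10}$ and an affine space, and $Z_\beta$ is the preimage of $E_{10}^Q$. By Example~\ref{ex:quadric}, the $Z_\beta$ make $T(B)$ an absolute bouquet of codimension $12$. Now apply Lemma~\ref{lem:roof}~(2).
\end{proof}

\subsection{Maps to the quadric}

Write $Q=Q_2$ and $E^Q=E_2^Q$. Since $q=\frac14-(z-\frac12)^2-v\cdot y$, the group $G=\mathrm{Sp}_4=\mathrm{Spin}_5$ acts on $\A^5$ by affine maps which preserve $q$ and fix $o=(0,0,\frac12)$. We have $Q=G/(\mathrm{SL}_2\times\mathrm{SL}_2)$. For a smooth affine variety $Y$ we use the following results.
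\begin{itemize}
\item $Q$ is $\A^1$-equivalent to $\PP^1\wedge\PP^1$ (Theorem~2 in \cite{ADF}).
\item $\PP^1\wedge\PP^1$ is $\A^1$-simply connected, and its group of pointed self-maps in the $\A^1$-homotopy category is $GW(\C)=\Z$, generated by the identity (\cite{Mo12}, Theorem~6.38 and Corollary~6.43).
\item Every map from $Y$ to $Q$ in the $\A^1$-homotopy category is represented by a morphism, and two representatives are joined by a chain of homotopies $Y\times\A^1\to Q$ (Theorem~4.2.2 in \cite{AHW}).
\item A morphism $Y\times\A^1\to G$ which is $1$ on $Y\times0$ is a product of morphisms to root subgroups (Theorem~1.3 in \cite{St14}).
\end{itemize}
The passage from homotopies to elementary transformations in the next lemma is in the spirit of \cite{Fa16}.

\begin{lemma}\label{lem:quadric}
Let $T$ be a bouquet over $\Lambda$ of codimension $2$. Every class in $H^4(T_0,\Z)$ is of the form $f^*[E^Q]$ for a morphism $f\colon T_0\to Q$. If $f$ and $f'$ give the same class, then
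\[f'=\exp(\theta_1N_1)\cdots\exp(\theta_rN_r)\,f\]
with nilpotent elements $N_i\in\operatorname{Lie}G$ and functions $\theta_i$ on $T_0$.
\end{lemma}

\begin{proof}
The cells and their complement in $T_0$ are stably trivial, hence $\A^1$-contractible. By homotopy purity (\cite{MV99}, \S3, Theorem~2.23), $T_0$ is $\A^1$-equivalent to a wedge of copies of $\PP^1\wedge\PP^1$, one for each cell. So the maps from $T_0$ to $Q$ in the homotopy category are classified by one integer per cell. By complex realization, these integers are the coefficients of the pullback of $[E^Q]$. This proves the first claim. It also reduces the second to the ends $f=f_0$ and $f'=f_1$ of a homotopy $(f_t)\colon T_0\times\A^1\to Q$.

The pullback of the torsor $G\to Q$ under $(f_t)$ amounts to two vector bundles of rank two with trivialized determinants. By \cite{Li81}, there is an isomorphism $\psi$ from the pullback under the constant homotopy $f_0$ to this torsor which is the identity for $t=0$. The determinants are automatically respected, since units on $T_0\times\A^1$ do not depend on $t$. The expression $\psi(k)k^{-1}$, for $k\in G$ in the fiber of the first torsor, descends to a morphism $\gamma\colon T_0\times\A^1\to G$ with $\gamma_0=1$ and $f_t=\gamma_tf_0$. Now apply the last of the quoted results and put $t=1$.
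\end{proof}

\subsection{Special maps}

Let $T$ be a bouquet over $\Lambda$ of codimension $2$. A \emph{special map} is a $\Gamma$-morphism $j\colon T\to R(A)$ over $\Lambda$ whose components satisfy $\lambda_\beta=x_\beta$ for all $\beta\in A$. Then $\xi_\beta$ maps $T_0$ to $Q$, and we obtain an equivariant family of classes
\[\cl_\beta(j)=(\xi_\beta|T_0)^*[E^Q]\in H^4(T_0,\Z),\qquad\beta\in A.\]

Fix $\beta\in A$. Put $m_\beta=\lambda_\beta x_\beta$, and $m_\alpha=x_\alpha$ for $\alpha\neq\beta$. The equation $F_\beta=0$ becomes
\[q(\xi_\beta)-c_\beta\lambda_\beta=\sum_{\alpha\in B}t_{\beta\alpha}m_\alpha.\]
The following formulas, with parameter $\theta$, therefore define actions of the additive group on $R(A)$. Variables which are not mentioned stay fixed.
\begin{itemize}
\item[(a)] $\xi_\beta\mapsto\exp(\theta N)\xi_\beta$, where $N\in\operatorname{Lie}G$ is nilpotent.
\item[(b)] $\xi_\beta\mapsto\xi_\beta+\theta m_\alpha w$ and $t_{\beta\alpha}\mapsto t_{\beta\alpha}+\bigl(q(\xi_\beta+\theta m_\alpha w)-q(\xi_\beta)\bigr)/m_\alpha$, where $w\in\C^5$ and $\alpha\in B$.
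\item[(c)] $t_{\beta\alpha}\mapsto t_{\beta\alpha}+\theta m_{\alpha'}$ and $t_{\beta\alpha'}\mapsto t_{\beta\alpha'}-\theta m_\alpha$, where $\alpha\neq\alpha'$.
\end{itemize}
Actions belonging to different $\beta$ commute. So each of them, together with its $\Gamma$-conjugates, gives a $\Gamma$-equivariant action $\nu\colon\C^\Gamma\times R(A)\to R(A)$. A function $\theta$ on $T$ and its translates define a $\Gamma$-morphism $\Theta\colon T\to\C^\Gamma$. We call the passage from $j$ to $\nu(\Theta,j)$ a \emph{move}. Moves take special maps to special maps with the same classes. They also preserve $\Gamma$-simplicity by Lemma~\ref{lem:simple}, since both $\nu$ and the projection to $R(A)$ are $\Gamma$-trivial.

\begin{lemma}\label{lem:special}
Every equivariant family of classes in $H^4(T_0,\Z)$ indexed by $A$ comes from a special map $T\to R(A)$. Two special maps with the same classes differ by finitely many moves.
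\end{lemma}

\begin{proof}
Since $\Gamma$ acts freely on $A$, it suffices to treat the components with index $\beta$ for one $\beta$ in each orbit. Let $J$ be the ideal on $T$ generated by $x_\beta^2$ and the $x_\alpha$ with $\alpha\neq\beta$. For a special map these generators are the $m_\alpha$. Since $T$ is flat over $\Lambda$, their relations are generated by Koszul relations, and $(J:x_\beta)$ is the ideal of $T_0$.

Represent the given class by $f\colon T_0\to Q$, and extend $f$ to $\xi\colon T\to\A^5$. Then $q(\xi)\equiv c'x_\beta$ modulo $J$ for some function $c'$. Multiplying $\xi-o$ by $1+\theta x_\beta$ changes $q(\xi)$ by $-\frac12\theta x_\beta$ modulo $J$. So we can arrange $q(\xi)-c_\beta x_\beta\in J$, which provides the $t_{\beta\alpha}$.

Now let $\xi$ and $\xi'$ be the components $\xi_\beta$ of two special maps with the same classes. By Lemma~\ref{lem:quadric} and moves of type (a), we may assume that they agree on $T_0$. Write $\xi'-\xi\equiv x_\beta w$ modulo $J$. From $q(\xi)\equiv c_\beta x_\beta\equiv q(\xi')$ we get $dq_\xi(w)=0$ on $T_0$. The tangent bundle of $Q$ is generated by the vector fields of nilpotent elements $N_i$. Hence $w=\sum\theta_iN_i(\xi)$ on $T_0$ for suitable functions $\theta_i$. After the moves $\exp(x_\beta\theta_iN_i)$ we have $\xi\equiv\xi'$ modulo $J$, and after moves of type (b) we have $\xi=\xi'$. The difference of the two vectors $(t_{\beta\alpha})_\alpha$ is now a relation between the $m_\alpha$. It is removed by moves of type (c).
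\end{proof}

Let $T$ be indexed by $B$. Then $H^4(T_0,\Z)$ is a free $\Z\Gamma$-module with basis $[E_1],[E_2]$, where $1$ and $2$ are the representatives of $B_1$ and $B_2$. The \emph{matrix} of a special map $j\colon T\to R(B)$ is the $2\times2$ matrix over $\Z\Gamma$ whose rows express $\cl_1(j)$ and $\cl_2(j)$ in this basis.

\begin{proposition}\label{prop:elementary}
If the matrix of a special map $T\to R(B)$ is a product of elementary matrices, then the map is $\Gamma$-simple.
\end{proposition}

\begin{proof}
Consider two special maps with the same matrix, possibly on different bouquets. By Lemma~\ref{lem:roof}~(1) and Lemma~\ref{lem:special}, their pullbacks to a third bouquet differ by moves. By Lemma~\ref{lem:simple}, one of them is $\Gamma$-simple if and only if the other is. So $\Gamma$-simplicity depends only on the matrix. Let $\mathcal M$ be the set of matrices for which it holds.

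The projection $T(B)\to R(B)$ is special, and its matrix is the identity. So $1\in\mathcal M$ by Lemma~\ref{lem:models}~(3). If one variety over $\Lambda$ carries two bouquet structures whose bases differ by a matrix $M$, then $\mathcal MM=\mathcal M$. We exhibit enough such matrices.

Relabeling cells gives $\diag(g,1)$ and the transposition. In $T(B)$ we may use $z_\beta=0$ in place of $z_\beta=1$ for $\beta\in B_1$. The old and the new cell together form a fiber of the smooth map $v\colon T_0\to\C^2$, so their classes add up to zero. This gives $\diag(-1,1)$.

Finally consider the variety over $\C^2\times\Lambda$ with equations
\[z_\beta(1-z_\beta)(2-z_\beta)=(v/\beta-e)\cdot y_\beta+\sum_{\alpha\in B}t_{\beta\alpha}x_\alpha,\qquad\beta\in B_1.\]
Put $E_\beta^i=\{x=0,\ v=\beta e,\ z_\beta=i\}$ for $i=0,1,2$. As in Lemma~\ref{lem:models}~(2), any two of these three families are the cells of a bouquet structure. Since $[E_\beta^0]+[E_\beta^1]+[E_\beta^2]=0$, we obtain the matrix $\left(\begin{smallmatrix}-1&-1\\0&1\end{smallmatrix}\right)$.

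The group generated by these matrices contains all elementary matrices over $\Z\Gamma$.
\end{proof}

\section{The Retract Theorem}

\subsection{The Retract Theorem}

We can now prove the result announced in the introduction.

\begin{Rtheorem}
There is a smooth rational complex affine variety $X$ which is a retract of affine space and satisfies $\tau(X^m)=\varphi^{-4m}$ for all $m\geq0$. In particular, $X\times\A^k$ is not an affine space for any $k$, and the powers of $X$ are pairwise not stably isomorphic.
\end{Rtheorem}

A retract of affine space is $\A^1$-contractible, and a principal bundle under a unipotent group is a trivial fibration. With Lemma~\ref{lem:torsion}~(1) we obtain

\begin{corollary}
There are infinitely many stable isomorphism classes of smooth affine $\A^1$-contractible complex varieties which are not the base of a unipotent principal bundle whose total space is an affine space.
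\end{corollary}

\subsection{The proof of the Retract Theorem}

The element $u=g+g^{-1}-1$ is a unit of $\Z\Gamma$, with inverse $g^2+g^{-2}-1$. By Lemma~\ref{lem:special} there is a special map
\[j\colon T(B_1)\to R(B_1)\qquad\text{with}\qquad\cl_1(j)=u[E_1].\]
By Lemma~\ref{lem:models}, the varieties $\tw{T(A)}$ and $\tw{R(A)}$ are connected. They are cut out transversally in products of $D$ with affine spaces, so their tangent bundles are stably trivial.

\begin{lemma}\label{lem:mainextension}
There is an embedding of $\tw{R(B_1)}$ into an affine space $W_1$ such that $(W_1,\tw{R(B_1)},\tw j)$ satisfies the assumptions of Proposition~\ref{prop:retract}.
\end{lemma}

\begin{proof}
We first make $j$ a retract of a $\Gamma$-simple map. The projection $\rho\colon T(B)\to T(B_1)$ has a section $\varepsilon$, which is given for $\beta\in B_2$ by
\begin{equation}\label{eq:null}
\lambda_\beta=x_\beta,\qquad z_\beta=c_\beta x_\beta,\qquad t_{\beta\beta}=-c_\beta^2,\qquad t_{\beta\alpha}=0\ \ (\alpha\neq\beta)
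\end{equation}
and $y_\beta=0$. The formulas \eqref{eq:null} together with $(v_\beta,y_\beta)=(e,0)$ define a special map $j_0\colon T(B_1)\to R(B_2)$ whose classes are zero.

Choose a special map $j_2\colon T(B)\to R(B_2)$ with $\cl_2(j_2)=u^{-1}[E_2]$. The section $\varepsilon$ misses the cells indexed by $B_2$, so the classes of $j_2\varepsilon$ vanish. By Lemma~\ref{lem:special}, finitely many moves take $j_2\varepsilon$ to $j_0$. Pull back their parameters by $\rho$ and apply the resulting moves to $j_2$. We may thus assume $j_2\varepsilon=j_0$.

The special map
\[\widehat\jmath=(j\rho,j_2)\colon T(B)\to R(B)=R(B_1)\times_\Lambda R(B_2)\]
has the matrix $\diag(u,u^{-1})$. By Whitehead's lemma this is a product of elementary matrices. So $\widehat\jmath$ is $\Gamma$-simple by Proposition~\ref{prop:elementary}.

Next we treat the ambient spaces. Put $V=V(B)$ and $V_1=V(B_1)\times\C^{B_2}$, and identify $R(B_1)$ with $R(B_1)\times0\subset V_1$. Let $\pi\colon V\to V_1$ be given by the projection to $V(B_1)$ and the functions $F_\beta$, $\beta\in B_2$. Let $\iota\colon V_1\to V$ keep the coordinates of $V(B_1)$ and be given for $\beta\in B_2$ by \eqref{eq:null} and
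\[(v_\beta,y_\beta)=(e,-r_\beta e),\]
where the $r_\beta$ are the coordinates of $\C^{B_2}$. Substitution gives $F_\beta\iota=r_\beta$. Consequently
\begin{equation}\label{eq:retract}
\pi\iota=\id,\quad \pi^{-1}(R(B_1))=R(B),\quad \iota^{-1}(R(B))=R(B_1),\quad \pi\widehat\jmath=j\rho,\quad \widehat\jmath\varepsilon=\iota j.
\end{equation}

All these maps are equivariant. We twist them and omit $\natural$ from the maps. Embed $D$ into $\A^2$ as the zero fiber of $\delta=b'(1-b^2)-1$, and write $\tw V=D\times\A^{n}$ and $\tw V_1=D\times\A^{n_1}$. By Proposition~\ref{prop:extension}, there is an affine space $W'$ such that $(W,\tw{R(B)}\times0,\widehat\jmath)$ has the extension property for $W=\A^2\times\A^n\times W'$. Put $W_1=\A^2\times\A^{n_1}\times W'$. In it, $\tw{R(B_1)}\times0$ is the zero fiber of a morphism which is smooth along this fiber.

Extend $\pi$ and $\iota$ to morphisms over $\A^2$, and take their products with the identity of $W'$. The relations \eqref{eq:retract} remain valid, except that $\pi\iota$ may now differ from the identity by a multiple of $\delta$ in the factor $\A^{n_1}$.

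Let $(w_1,l_1)$ be an admissible pair for $j$ on a closed subscheme $Z'$ of an affine scheme $Z$. By \eqref{eq:retract}, the pair $(\iota w_1,\varepsilon l_1)$ is admissible for $\widehat\jmath$. Extend it to a pair $(w,l)$ on $Z$. Then $(\pi w,\rho l)$ is admissible for $j$, and it restricts to $(\pi\iota w_1,l_1)$ on $Z'$. Adding a multiple of $\delta$ to the $\A^{n_1}$-component of $\pi w$ does not affect admissibility. For a suitable multiple we obtain an extension of $(w_1,l_1)$.
\end{proof}

\begin{lemma}\label{lem:maintorsion}
Let $Z$ be a smooth contractible affine variety. Then $\tau(\tw j\times\id_Z)=\varphi^{-4}$.
\end{lemma}

\begin{proof}
Both $T(B_1)$ and $R(B_1)$ are absolute bouquets of codimension $12$ indexed by $\Gamma$. We claim that in degree $24$
\begin{equation}\label{eq:degree}
j^*[E_1^R]=\pm u[E_1].
\end{equation}
The equation $F_1=0$ defines a morphism $R(B_1)\to Q_{12}$ whose first group of coordinates is $(v_1,\ell_1)$. It pulls $[E_{12}^Q]$ back to $[E_1^R]$. Interchanging the dual coordinates $c_1+t_{11}x_1$ and $\lambda_1$ is an automorphism of $Q_{12}$. So the subvariety
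\[E'=\{\lambda_1=0,\ x_\alpha=0\text{ for }\alpha\neq1,\ \xi_1\in E^Q\}\]
has the class $\pm[E_{12}^Q]$. The composite $T(B_1)\to Q_{12}$ is transversal to
\[\{\lambda_1=0,\ x_\alpha=0\text{ for }\alpha\ne1\}\cong Q\times\A^{10},\]
with preimage $T(B_1)_0$, because $j$ is special. So the pullback of $[E']$ is the Gysin image of $\cl_1(j)$. This proves \eqref{eq:degree}.

Let $Y$ be either of the two bouquets, and let $E$ be its cell with index $1$. Then $\tw Y\times Z$ contains the closed subvariety $C\times E\times Z$, and the complement is a trivial fibration over $D\times Z$. We have $\Phi H_c^*(D\times Z)=0$. So restriction to the closed subvariety, followed by integration over $E$, gives an isomorphism
\begin{equation}\label{eq:identify}
\Phi H_c^*(\tw Y\times Z)\longrightarrow\Phi H^*_c(C\times Z).
\end{equation}
By Theorem~\ref{thm:volume}~(2) and Lemma~\ref{lem:torsion}~(1), it carries $\mu_{\tw Y\times Z}$ to $\tau(D\times Z)\mu_{C\times Z}$. This volume is the same for both bouquets. Hence $\tau(\tw j\times\id_Z)$ can be computed from the endomorphism which $(\tw j\times\id_Z)_!$ induces on the right hand side of \eqref{eq:identify}.

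We have $H^*(\tw Y)=(H^*(C)\otimes H^*(Y))^\Gamma$, and the dual of \eqref{eq:identify} is induced by the Gysin map $\alpha\mapsto\sum_{\gamma\in\Gamma}\gamma\alpha\otimes\gamma[E]$. By \eqref{eq:degree}, and since $u$ is invariant under $g\mapsto g^{-1}$, the endomorphism is $\pm u$.

The space $\Phi H_c^*(C\times Z)\cong\Phi S$ has dimension two and lies in odd degree. On it, $u$ acts as $\varphi^{-1}-1=-\varphi^{-2}$. So the endomorphism multiplies the line $L(C\times Z)$ by $\varphi^4$, and it carries every norm to $\varphi^{-4}$ times that norm.
\end{proof}

Now apply Proposition~\ref{prop:retract} to the triple of Lemma~\ref{lem:mainextension}. We obtain a smooth rational retract $X$ of affine space and a morphism $h\colon X\to W_1$. Let $Z$ be a smooth contractible affine variety. By Lemma~\ref{lem:torsion}, properties (1) and (2) of $h$ give $\tau(h\times\id_Z)=\tau(\tw j\times\id_Z)$. With Lemma~\ref{lem:maintorsion} it follows that
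\[\tau(X\times Z)=\tau(h\times\id_Z)\,\tau(W_1\times Z)=\varphi^{-4}\,\tau(Z).\]
Taking $Z=X^{m-1}$, we get $\tau(X^m)=\varphi^{-4m}$ by induction. The remaining assertions follow from Lemma~\ref{lem:torsion}~(1). This proves the Retract Theorem.

\end{document}
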